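\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\src}{\mathsf{in}}
\newcommand{\snk}{\mathsf{out}}

\title{Nearly Linear Lower Bounds for Online and Offline\\ Vertex-Connectivity Augmentation via Hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study connectivity augmentation under vertex failures. The input is a graph, a set of links, and demand pairs that are each joined by $k$ internally vertex-disjoint paths. The task is to buy few links so that each pair is joined by $k+1$ such paths. For edge failures in a $k$-edge-connected graph, recent online algorithms have competitive ratios that do not depend on $k$. For vertex failures some dependence on $k$ is necessary, but its order has remained open, even offline.

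We show that the dependence is at least nearly linear in both models. For every $\eps>0$, every randomized online algorithm has competitive ratio at least $k^{1-\eps}$ on $n$-vertex graphs with $\log n\le k^{\eps}$, regardless of its running time. Offline, a $k^{1-\eps}$-approximation is NP-hard under randomized reductions, even if all pairs share a root. This matches Nutov's $O(k\log k)$-approximation for rooted $k$-vertex-connectivity and so determines the exponent of $k$ for that problem. The previous hardness factors were $k^{1/5-\eps}$ in the rooted case and $k^{1/3-\eps}$ for general vertex-connectivity survivable network design.
\end{abstract}

\section{Introduction}

In a network augmentation problem, a given network already tolerates some failures, and we buy extra edges, called links, so that it tolerates one more. In the online version, requirements arrive over time and purchases cannot be undone.

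For edge failures in a $k$-edge-connected graph, the online problem is now well understood. After work of Naor, Umboh and Williamson~\cite{NUW22} on trees and of Garg and Subramanian~\cite{GS26} on general graphs, Hathcock, Subramanian, Umboh and Zlatin~\cite{HSUZ26} obtained the ratio $O(\log n\log\log n)$ for weighted links under cut arrivals. Garg, Hommelsheim and Lindermayr~\cite{GHL26} obtained the optimal ratio $O(\log n)$ when terminal pairs arrive. These bounds are independent of $k$, because minimum edge cuts have the same simple structure for every $k$.

Minimum vertex cuts have no such structure, and we ask how much its absence costs. Write $\kappa_H(s,t)$ for the maximum number of internally vertex-disjoint $s$--$t$ paths in $H$.

\begin{problem}[Steiner Vertex-Connectivity Augmentation, SVCA]
We are given an undirected graph $G$ on $n$ vertices, a set $L$ of links, an integer $k$, and demand pairs $(s,t)$ with $\kappa_G(s,t)\ge k$. Find a smallest $B\subseteq L$ with $\kappa_{G+B}(s,t)\ge k+1$ for all demand pairs. The instance is \emph{rooted} if all pairs have the same vertex $t$.
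\end{problem}

\begin{problem}[Online SVCA]
Only $G$, $L$ and $k$ are known at the start. The demand pairs arrive one by one, and each must be satisfied on arrival by irrevocably buying links.
\end{problem}

SVCA is a special case of the vertex-connectivity survivable network design problem (VC-SNDP), which allows arbitrary edge costs and arbitrary pairwise requirements. When all pairs share a root and have requirement $k$, VC-SNDP is called \emph{rooted $k$-connectivity}.

Nutov~\cite{Nut12} gave an $O(k\log k)$-approximation for rooted $k$-connectivity. Chakraborty, Chuzhoy and Khanna~\cite{CCK08} showed that a factor $k^{\Omega(1)}$ is unavoidable. Later work~\cite{CLNV14,Lae14,Man19,MZ24} raised the exponent to $1/5-\eps$ for the rooted problem and to $1/3-\eps$ for VC-SNDP.

Online, Long, Mahabadi and Tarnawski~\cite{LMT26} gave an $O((k+\log n)\log n)$-competitive algorithm for the case where all of $G$ is $k$-vertex-connected. They also derived an unconditional lower bound of $2^{\Omega(\sqrt{\log n})}$ from a result of Hoppenworth, Long, Mahabadi and Tarnawski~\cite{HLMT26} on directed graphs. This leaves two questions.

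\begin{itemize}
\item[] \textbf{Question 1:} Does Online SVCA admit a competitive ratio of the form $k^{1-\delta}\,\mathrm{polylog}(n)$ with $\delta>0$?
\item[] \textbf{Question 2:} Is the nearly linear dependence on $k$ in the offline rooted approximation necessary?
\end{itemize}

\subsection{Our Results}

We answer both questions. The first result needs no complexity assumption.

\begin{theorem}\label{thm:online}
For every $\eps>0$ and all sufficiently large $k$, there are a graph with $n\le 2^{k^{\eps}}$ vertices and a set of links on which every randomized algorithm for Online SVCA has competitive ratio at least $k^{1-\eps}$ against an oblivious adversary.
\end{theorem}

Taking $\eps<\delta/(c+1)$ shows that no algorithm for Online SVCA or online VC-SNDP is $O(k^{1-\delta}\log^c n)$-competitive, for any constants $\delta,c>0$. The second result is offline, and it holds already for rooted instances.

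\begin{theorem}\label{thm:offline}
For every $\eps>0$ and every sufficiently large constant $k$, approximating rooted SVCA within a factor $k^{1-\eps}$ is NP-hard under randomized reductions. If $k$ is part of the input, then for all constants $\delta,c>0$ there is no polynomial-time $O(k^{1-\delta}\log^c n)$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$.
\end{theorem}

In \emph{subset $k$-connectivity}, every two vertices of a given terminal set must be $k$-connected.

\begin{corollary}\label{cor:sndp}
For every $\eps>0$ and every sufficiently large constant $k$, rooted $k$-connectivity, subset $k$-connectivity with at least $2k$ terminals, and VC-SNDP with requirements at most $k$ are NP-hard to approximate within $k^{1-\eps}$ under randomized reductions. This holds with edge costs in $\{0,1\}$.
\end{corollary}

The first two problems admit ratios $O(k\log k)$~\cite{Nut12} and $O(k\log^2k)$~\cite{Lae15}. Hence, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the best approximation ratio for each of them is $k^{1\pm o(1)}$.

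We do not prove an online upper bound matching Theorem~\ref{thm:online}. In our graphs the demand pairs are $k$-connected but some other vertices are not, so the theorem does not apply to the special case solved in~\cite{LMT26}.

\subsection{Our Techniques}

Both proofs pass through a generalization of hitting set that we call \emph{path covering}. Its ground set consists of \emph{items}, each of which is a pair of a \emph{cell} and one of $q$ labels. A request is an acyclic digraph on items, and it is satisfied by buying all items on some path through it. We build instances in which a good solution buys one label per cell, while an algorithm must buy almost $q$. We then realize them with $k$ only slightly larger than $q$.

\subsubsection{From path covering to graphs}
Earlier reductions start from label cover, and their connectivity requirement is at least the product of the alphabet size and the degree of the instance. The hardness gap is at most each of these two factors, so they cannot give a linear bound. Our requirement is a sum instead: it is proportional to the number of items in a request plus the number of requests that overlap it. We achieve this by putting all wiring of a request on vertices that other requests cannot exploit. Simulating a directed path by an alternating path follows Lando and Nutov~\cite{LN09}. Neutralizing a vertex by joining it to both terminals follows~\cite{KKL04,CCK08}.

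\subsubsection{From a constant gap to a nearly linear gap}
The main step is to obtain a gap of almost $q$ with requests that have little more than $q$ items. We start from a test over a constant alphabet that is sound against lists of constant size. A cell stands for an array of $O(\log q)$ variables of the test, and its intended label is a hash of their values. A request changes a small set of positions in the array and runs the test on these positions many times. It insists that the remaining positions contribute the same amount $h$ to the hash every time. It therefore has to remember only $h$ and the few changed values.

To cheat, a solution must offer many substantially different values on the changed positions for a single $h$. But a cell does not know which positions will change. We show that offering this freedom for a noticeable fraction of the position sets takes almost $q$ labels.

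Changing a few hidden coordinates of a long tuple is borrowed from smooth parallel repetition (see~\cite{KMS17}). The hash is simple tabulation, and we analyze it by the collision argument behind the leftover hash lemma~\cite{ILL89}. We reduce overlaps by copying and subsampling, as in~\cite{Lae14,Man19}.

\subsubsection{From computational hardness to uncertainty}
Offline, the test is an ordinary label cover constraint. Online, it is the classical test that recovers a value of a low-degree polynomial from points on a random line~\cite{BF90}. Each round reveals a few coefficients of a hidden polynomial. The offline solution hashes this polynomial once. The purchases of an online algorithm, unless they are already expensive, are unlikely to fit the next coefficients, so it pays again in every round.

\subsection{Related Work}

\paragraph{Offline vertex connectivity.}
Kortsarz, Krauthgamer and Lee~\cite{KKL04} proved label cover hardness for VC-SNDP with large requirements. Chuzhoy and Khanna~\cite{CK12} gave an $O(k^3\log n)$-approximation. The best earlier hardness exponents that we know of, quoted above, are due to Minzer and Zheng~\cite{MZ24} and rest on their two-query PCP with a nearly optimal alphabet-soundness tradeoff. Our proof needs only label cover with small constant soundness, over an arbitrarily large constant alphabet.

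\paragraph{Online survivable network design.}
Gupta, Krishnaswamy and Ravi~\cite{GKR12} gave an $\widetilde O(k\log^3n)$-competitive algorithm for general edge-connectivity requirements. For rooted vertex connectivity, Naor, Panigrahi and Singh~\cite{NPS11} obtained an $O(k\log n/\eps)$-competitive algorithm that provides $k/(2+\eps)$ of the $k$ requested paths.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} defines path covering, and Section~\ref{sec:graph} reduces it to SVCA. Section~\ref{sec:hard} builds path covering instances from a test. Section~\ref{sec:offline} proves the offline results, and Section~\ref{sec:online} proves the online result.

\section{Preliminaries}\label{sec:prelim}

We write $[N]=\{1,\dots,N\}$, and logarithms are in base $2$. An edge $st$ counts as one path in $\kappa(s,t)$. A randomized online algorithm is $\rho$-competitive if, on every fixed sequence of demands, its expected cost is at most $\rho$ times the offline optimum.

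\subsection{Path Covering}

\begin{definition}
A \emph{path covering system} has a finite set of \emph{items}, a finite set $Z$ of \emph{keys}, and a family $\mathcal R$ of \emph{diagrams}. A diagram $R$ is an acyclic digraph whose nodes are a source $\src$, a sink $\snk$, and a set $I_R$ of items. It has no arc from $\src$ to $\snk$. For each key $z$, it declares each of its items \emph{open} or \emph{closed}.

A set $B$ of items \emph{satisfies} $(R,z)$ if $R$ has an $\src$--$\snk$ path whose inner nodes all lie in $B$ and are open for $z$. Two diagrams \emph{overlap} if they share an item, and $\Delta_R$ is the number of other diagrams that overlap $R$.
\end{definition}

We say that $B$ \emph{masters} $R$ if it satisfies $(R,z)$ for more than half of the keys $z$. Satisfying and mastering are both preserved when $B$ grows.

\subsection{Label Cover}

The following consequence of the PCP theorem and parallel repetition is used only for the offline results.

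\begin{theorem}[\cite{AS98,ALMSS98,Raz98,Fei98}]\label{thm:lc}
For every $\eta>0$ there is a finite alphabet $\Sigma$ for which the following is NP-hard. Given a regular bipartite graph with vertex set $\X$ and a nonempty set of allowed label pairs for each edge, distinguish the case that some labeling $\X\to\Sigma$ satisfies all edges from the case that every labeling satisfies at most an $\eta$ fraction of them.
\end{theorem}

The theorem is usually stated for biregular graphs. Replacing each vertex by as many twins as its degree makes the graph regular and preserves the optimal fraction.

\section{From path covering to vertex-connectivity augmentation}\label{sec:graph}

\begin{lemma}\label{lem:graph}
Suppose a path covering system with item set $I$ satisfies $|Z|+3|I_R|+\Delta_R\le k$ for every diagram $R$. In time polynomial in $k$ and the size of the system, one can build a graph $G$ with $O(|I|+|Z|+k|\mathcal R|)$ vertices, one link for each item, and vertices $s_R$ $(R\in\mathcal R)$ and $t_z$ $(z\in Z)$, such that for every $B\subseteq I$,
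\[
\kappa_{G+B}(s_R,t_z)=\begin{cases}k+1&\text{if $B$ satisfies $(R,z)$,}\\ k&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
We call the vertices $s_R$ sources and the vertices $t_z$ sinks. The rest of the graph is as follows.
\begin{enumerate}
\item For each item $e$, create vertices $a_e,b_e,c_e$ and the edge $a_ec_e$. The link of $e$ is $a_eb_e$. Create one more vertex $c_{\src}$.
\item For each $R$ and $e\in I_R$, create vertices $f_{R,e},y_{R,e},g_{R,e}$ and the path $b_e\,f_{R,e}\,y_{R,e}\,g_{R,e}$. Create also $g_{R,\snk}$. For each arc $e\to e'$ of $R$, add the edge $c_e\,g_{R,e'}$.
\item Join $s_R$ to $a_e,f_{R,e},g_{R,e}$ for all $e\in I_R$, to $g_{R,\snk}$, and to the sources of all diagrams that overlap $R$. Join it also to $k-|Z|-3|I_R|-\Delta_R$ new padding vertices.
\item Join every sink to all other sinks, all sources, all padding vertices, and all vertices $b_e$ and $c_e$, including $c_{\src}$.
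\item For each $R$, $e\in I_R$ and $z$, join $t_z$ to $y_{R,e}$ if $e$ is open in $R$ for $z$, and to $g_{R,e}$ otherwise.
\end{enumerate}
Fix $R$ and $z$, write $s=s_R$ and $t=t_z$, and drop the subscript $R$. The vertex $s$ has exactly $k+1$ neighbors and meets no link, so $\kappa_{G+B}(s,t)\le k+1$.

Call a neighbor of $s$ a \emph{client} if it is neither equal nor adjacent to $t$. The clients are $a_e$ and $f_e$ for all $e\in I_R$, the vertices $g_e$ for open $e$, and $g_{\snk}$. Every other neighbor gives an $s$--$t$ path with at most two edges. Send $a_e$ to $c_e$, send $f_e$ to $b_e$, and send $g_e$ to $y_e$ for open $e$. These targets are distinct, adjacent to $t$, and not adjacent to $s$. Only $g_{\snk}$ is left without a path, so $\kappa_G(s,t)\ge k$.

Suppose $B$ satisfies $(R,z)$ by the path $\src=e_0,e_1,\dots,e_j,e_{j+1}=\snk$. Change the targets by sending $g_{e_{i+1}}$ to $c_{e_i}$ for $0\le i\le j$, and by sending $a_{e_i}$ to $b_{e_i}$ and $f_{e_i}$ to $y_{e_i}$ for $1\le i\le j$. All clients now have distinct targets adjacent to $t$, which gives $k+1$ paths.

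Conversely, suppose $G+B$ has $k+1$ internally disjoint $s$--$t$ paths. Then every neighbor of $s$ other than $t$ is the second vertex of one path and lies on no other path. Call the vertex that follows a client on its path its \emph{successor}. Successors are distinct and are not neighbors of $s$. In particular, no successor is a sink or the source of an overlapping diagram. This leaves the following options.
\begin{itemize}
\item The successor of $a_e$ is $c_e$, or it is $b_e$ and $e\in B$.
\item The successor of $f_e$ is $b_e$, or it is $y_e$ and $e$ is open. Indeed, if $e$ is closed, then every neighbor of $y_e$ is a neighbor of $s$ other than $t$, so a path cannot continue from $y_e$.
\item The successor of a client $g_{e'}$ is $c_e$ for some arc $e\to e'$, or, if $e'\ne\snk$, it is $y_{e'}$.
\end{itemize}
Thus $g_{\snk}$ takes $c_e$ for an item $e$ with an arc to $\snk$. This forces $a_e$ to take $b_e$, so $e\in B$. Then $f_e$ must take $y_e$, so $e$ is open. Then $g_e$ is a client and must take $c_{e''}$ for some arc $e''\to e$. We repeat the argument with $e''$. Since $R$ is acyclic, we eventually reach $\src$, and so $B$ satisfies $(R,z)$.
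\end{proof}

If there is only one key, the instance with demand pairs $(s_R,t_z)$ is rooted.

\section{Hard instances of path covering}\label{sec:hard}

Fix $\eps\in(0,1)$ and an integer $\alpha\ge2$, which will be the number of queries of the test. Let $\tau=\lceil(4\alpha+7)/\eps\rceil$. Fix an alphabet $\Sigma$ with $|\Sigma|\ge2$, which may depend on $\tau$, and let $m=(2|\Sigma|^{\tau^2})^{2\alpha}$. All of these are constants, and $k$ is sufficiently large in terms of them.

Let $\ell$ be the largest integer with $|\Sigma|^{\ell(\tau+2\alpha+3)}\le k$, and set
\[
A=|\Sigma|^{\ell},\qquad q=A^{\tau},\qquad \lambda=\lceil3\log q\rceil .
\]
By maximality of $\ell$, we have $k\le A^{\tau+2\alpha+4}$. Together with the choice of $\tau$, this gives
\begin{equation}\label{eq:params}
qA^{2\alpha+3}\le k\qquad\text{and}\qquad k^{1-\eps}\le q/A^{2\alpha+3}.
\end{equation}

\subsection{The hashing lemma}

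We work with $\ell$ rows and $m$ columns. For each position $(i,j)\in[\ell]\times[m]$, let $T_{i,j}\colon\Sigma\to\Zq$ be a table whose entries are chosen independently and uniformly. A \emph{pattern} $J\in[m]^{\ell}$ selects one position in each row. For a word $a\in\Sigma^{\ell}$, put
\[
T_J(a)=\sum_{i=1}^{\ell}T_{i,J_i}(a_i).
\]

\begin{definition}
A set $W\subseteq\Sigma^{\ell}$ is \emph{thin} if there are sets $S_1,\dots,S_{\ell}\subseteq\Sigma$, each of size at most $\tau$, such that every $a\in W$ has $a_i\notin S_i$ in at most $\ell/(2\alpha)$ rows.
\end{definition}

\begin{lemma}[Hashing]\label{lem:hash}
With probability at least $9/10$, the tables have the following property. For every $\Lambda\subseteq\Zq$ with $|\Lambda|\le q/A^4$, and for all but a $1/A$ fraction of the patterns $J$, the set $\{a\in\Sigma^{\ell}:h+T_J(a)\in\Lambda\}$ is thin for every $h\in\Zq$.
\end{lemma}

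\begin{proof}
In a sequence $\vec a=(a^0,\dots,a^{\tau})$ of words, call row $i$ \emph{new} for $a^j$ if $a^j_i\notin\{a^0_i,\dots,a^{j-1}_i\}$. Call the sequence \emph{spread} if each of $a^1,\dots,a^{\tau}$ has more than $\ell/(2\alpha)$ new rows. A set that is not thin contains a spread sequence: take any $a^0$ in it, and obtain $a^j$ from the failure of thinness for the sets $S_i=\{a^0_i,\dots,a^{j-1}_i\}$.

For a spread sequence, define
\[
D_{\vec a}(J)=\bigl(T_J(a^j)-T_J(a^0)\bigr)_{j=1}^{\tau}\in\Zq^{\tau},
\qquad
\gamma_{\vec a}=\Pr_{J,J'}\bigl[D_{\vec a}(J)=D_{\vec a}(J')\bigr],
\]
where $J$ and $J'$ are independent uniform patterns. We bound the expectation of $\gamma_{\vec a}$ over the tables.

Suppose that for every $j\in[\tau]$ there is a row $i$, new for $a^j$, with $J_i\ne J'_i$. The table entry $T_{i,J_i}(a^j_i)$ then occurs with coefficient $1$ in coordinate $j$ of $D_{\vec a}(J)-D_{\vec a}(J')$, and it occurs in no earlier coordinate. After fixing all other entries, the difference is therefore a triangular bijective function of these $\tau$ entries. So it vanishes with probability $q^{-\tau}$. The supposition fails for at most a $\tau m^{-\ell/(2\alpha)}=\tau2^{-\ell}q^{-\tau}\le q^{-\tau}$ fraction of the pairs $J,J'$. Hence $\E[\gamma_{\vec a}]\le2q^{-\tau}$.

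There are at most $A^{\tau+1}$ spread sequences. By Markov's inequality, with probability at least $9/10$ we have
\[
\sum_{\vec a}\gamma_{\vec a}\le20A^{\tau+1}q^{-\tau}.
\]
Fix such tables and a set $\Lambda$. Let $Q=\{(w_j-w_0)_{j=1}^{\tau}:w_0,\dots,w_{\tau}\in\Lambda\}$, so that $|Q|\le(q/A^4)^{\tau+1}$. If $J$ violates the conclusion for some $h$, then $D_{\vec a}(J)\in Q$ for some spread sequence $\vec a$. Two applications of the Cauchy--Schwarz inequality bound the probability of this by
\[
\sum_{\vec a}\sqrt{|Q|\,\gamma_{\vec a}}
\le\sqrt{|Q|\cdot A^{\tau+1}\cdot20A^{\tau+1}q^{-\tau}}
\le\sqrt{20A^{-\tau-2}}\le\frac1A.\qedhere
\]
\end{proof}

We call tables with this property \emph{good}.

\subsection{A random diagram}

Let $\X$ be a finite set of variables and $\Omega$ a finite set of outcomes. A \emph{test} is a random tuple $(x_1,\dots,x_{\alpha},\psi)$, where $\psi\colon\Sigma^{\alpha}\to\Omega$ and each $x_{\beta}$, taken by itself, is uniform on $\X$. Its outcome on an assignment $\sigma\colon\X\to\Sigma$ is $\psi(\sigma(x_1),\dots,\sigma(x_{\alpha}))$.

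Fix an integer $r\le\lambda$, test distributions $\D_1,\dots,\D_r$, and a key set $Z\subseteq\Omega^r$. Let $p=rA^{\alpha}\alpha\lambda$. For large $k$ we have $p\le A^{\alpha+1}\le q$.

\paragraph{Items.}
An \emph{array} is an element of $\X^{[\ell]\times[m]}$. Each array owns $100p^2$ \emph{cells}, so there are $M=100p^2|\X|^{\ell m}$ cells in total. An item is a pair $(v,w)$ of a cell $v$ and a label $w\in\Zq$. For an assignment $\sigma$, let $B_{\sigma}$ be the set of $M$ items that gives each cell of each array $Y$ the label $\sum_{i,j}T_{i,j}(\sigma(Y_{i,j}))$.

\paragraph{Drawing a diagram.}
A \emph{draw} $R$ consists of the following choices.
\begin{enumerate}
\item Choose an array $Y$ and a pattern $J$ independently and uniformly.
\item For each \emph{stage} $u\in[r]$ and each row $i\in[\ell]$, independently choose a test $(x_{u,i,1},\dots,x_{u,i,\alpha},\psi_{u,i})$ from $\D_u$. For $\beta\in[\alpha]$, let $Y^{u,\beta}$ be the array obtained from $Y$ by writing $x_{u,i,\beta}$ in position $(i,J_i)$ for every $i$.
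\item A \emph{slot} is a triple $(u,\mathbf a,\beta)$ with $u\in[r]$, $\mathbf a=(a^1,\dots,a^{\alpha})\in(\Sigma^{\ell})^{\alpha}$ and $\beta\in[\alpha]$. For each slot, choose $\lambda$ cells of $Y^{u,\beta}$ independently and uniformly.
\end{enumerate}
Each $Y^{u,\beta}$ is a uniform array and is independent of $J$. Thus each of the $p$ chosen cells is uniform among all $M$ cells.

For $h\in\Zq$, the \emph{chain} $C(h,u,\mathbf a)$ consists of the items $(v,\,h+T_J(a^{\beta}))$, where $\beta\in[\alpha]$ and $v$ is a cell chosen for the slot $(u,\mathbf a,\beta)$. The chain is \emph{open} for a key $z$ if $\psi_{u,i}(a^1_i,\dots,a^{\alpha}_i)=z_u$ in every row $i$. We say that $B$ satisfies $(R,z)$ if
\begin{equation}\label{eq:sat}
\text{for some $h\in\Zq$, every stage $u$ has a chain $C(h,u,\mathbf a)\subseteq B$ that is open for $z$.}
\end{equation}

If the $p$ chosen cells are distinct, the chains partition the $pq$ items of these cells, and the draw is a diagram in the following way. Make each chain a directed path, whose items are open when the chain is. Add an arc from the end of each $C(h,u,\mathbf a)$ to the start of each $C(h,u+1,\mathbf a')$. Finally, join $\src$ to the starts of the chains of stage $1$, and join the ends of the chains of stage $r$ to $\snk$. Satisfaction in this diagram is exactly condition~\eqref{eq:sat}.

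\begin{lemma}[Completeness]\label{lem:complete}
If for every $u$ all tests from $\D_u$ have outcome $z_u$ on $\sigma$, then $B_{\sigma}$ satisfies $(R,z)$ for every draw $R$.
\end{lemma}

\begin{proof}
Let $h$ be the sum of $T_{i,j}(\sigma(Y_{i,j}))$ over all positions with $j\ne J_i$. In stage $u$, take $a^{\beta}_i=\sigma(x_{u,i,\beta})$. The chain $C(h,u,\mathbf a)$ is open, and $B_{\sigma}$ gives every cell of $Y^{u,\beta}$ the label $h+T_J(a^{\beta})$.
\end{proof}

Call a set $B$ of items \emph{small} if $|B|\le Mq/A^5$. Given $B$ and an array $Y'$, let $\Lambda(Y')$ be the set of labels $w$ such that $(v,w)\in B$ for at least half of the cells $v$ of $Y'$. Put
\[
W(Y',J,h)=\{a\in\Sigma^{\ell}:h+T_J(a)\in\Lambda(Y')\}.
\]
If this set is thin, fix sets $S_i(Y',J,h)$ that witness it. Otherwise let all $S_i(Y',J,h)$ be empty. We say that stage $u$ of a draw \emph{admits} the outcome $\omega$ at $h$ if, for at least half of the rows $i$,
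\begin{equation}\label{eq:admit}
\omega\in\psi_{u,i}\bigl(S_i(Y^{u,1},J,h)\times\dots\times S_i(Y^{u,\alpha},J,h)\bigr).
\end{equation}

\begin{lemma}[Soundness]\label{lem:sound}
Fix good tables and a small set $B$. With probability at least $19/20$, a draw $R$ has the following property: for every key $z$ such that $B$ satisfies $(R,z)$, there is an $h$ at which every stage $u$ admits $z_u$.
\end{lemma}

\begin{proof}
We exclude two events. The first is that for some slot $(u,\mathbf a,\beta)$ and some label $w\notin\Lambda(Y^{u,\beta})$, all $\lambda$ cells $v$ of the slot have $(v,w)\in B$. Its probability is at most $pq2^{-\lambda}\le1/q$.

The second is that some set $W(Y^{u,\beta},J,h)$ is not thin. The average of $|\Lambda(Y')|$ over all arrays is at most $2|B|/M\le2q/A^5$. Hence $|\Lambda(Y^{u,\beta})|>q/A^4$ has probability at most $2/A$. Since $J$ is independent of $Y^{u,\beta}$, Lemma~\ref{lem:hash} and a union bound over $u$ and $\beta$ show that the second event has probability at most $3r\alpha/A$. As $r=O(\log A)$, the two bounds add up to at most $1/20$.

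Suppose neither event occurs and~\eqref{eq:sat} holds with $h$. Consider the open chain $C(h,u,\mathbf a)\subseteq B$ of stage $u$. For each $\beta$, the word $a^{\beta}$ lies in the thin set $W(Y^{u,\beta},J,h)$, so it leaves the witnessing sets in at most $\ell/(2\alpha)$ rows. In at least half of the rows, none of the $\alpha$ words leaves them. Since the chain is open, these rows satisfy~\eqref{eq:admit} with $\omega=z_u$.
\end{proof}

\subsection{Sampling a system with few overlaps}

Let $d=100q$, and suppose each \emph{round} $\nu\in[d]$ has its own test distributions $\D_{\nu,1},\dots,\D_{\nu,r}$. Choose the tables, and then make $M$ independent draws for each round. Discard a draw if
\begin{itemize}
\item it chooses some cell twice, or
\item it shares cells with more than $100p^2$ other draws of its round, or
\item it shares cells with more than $10^4qp^2$ other draws in total.
\end{itemize}
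The remaining draws form the family $\mathcal R$.

If $|Z|\le qA$, then by~\eqref{eq:params} every $R\in\mathcal R$ satisfies
\[
|Z|+3|I_R|+\Delta_R\le qA+3qp+10^4qp^2\le qA^{2\alpha+3}\le k.
\]
So Lemma~\ref{lem:graph} applies, whatever the random choices were. The size of the resulting graph and the time to build it are $\mathrm{poly}(k)\cdot|\X|^{O(\log k)}$.

\begin{lemma}\label{lem:sample}
Suppose that for all good tables, every small $B$ and every round, $B$ masters a draw of that round with probability at most $1/10$. Then with probability at least $3/4$, every small $B$ leaves at least $60qM$ diagrams of $\mathcal R$ unmastered.
\end{lemma}

\begin{proof}
There are $N=100qM$ draws. A draw repeats a cell with probability at most $\binom p2/(100p^2)\le1/200$. Two different draws share a cell with probability at most $p^2/M$. By Markov's inequality, each of the other two rules applies to a given draw with probability at most $1/100$. So at most $N/40$ draws are discarded in expectation, and more than $N/5$ are discarded with probability at most $1/8$.

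Fix good tables and a small $B$. By Hoeffding's inequality, $B$ masters more than $N/5$ draws with probability at most $e^{-2N/100}=e^{-2qM}$. There are only $2^{qM}$ sets of items, so with probability at least $99/100$ no small set does so.

Including the chance that the tables are not good, the total failure probability is at most $1/8+1/100+1/10<1/4$. If there is no failure, every small $B$ leaves at least $3N/5=60qM$ remaining draws unmastered.
\end{proof}

\section{A $k^{1-\eps}$ hardness bound for rooted SVCA}\label{sec:offline}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
We may assume $\eps<1$. Take $\alpha=2$, and take $\Sigma$ from Theorem~\ref{thm:lc} with $\eta=1/(4\tau^2)$. Given a label cover instance on $\X$, the test chooses a uniform edge and lists its endpoints $x_1,x_2$ in random order. The function $\psi\colon\Sigma^2\to\{0,1\}$ indicates the allowed pairs. By regularity, each endpoint is uniform on $\X$.

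Use this test in all stages of all rounds, with $r=\lambda$ and the single key $z=(1,\dots,1)$. Build $\mathcal R$, apply Lemma~\ref{lem:graph}, and demand all pairs $(s_R,t_z)$. This is a rooted instance. It is feasible because every edge has an allowed pair.

If a labeling $\sigma$ satisfies all edges, then $B_{\sigma}$ is a solution of size $M$ by Lemma~\ref{lem:complete}.

Now suppose every labeling satisfies at most an $\eta$ fraction of the edges. Fix good tables and a small $B$. Condition on $Y$ and $J$, and fix $h$, a stage $u$ and a row $i$. Condition further on the tests in the other rows, and on which side of the bipartite graph comes first in row $i$. Then $S_i(Y^{u,1},J,h)$ depends only on the first endpoint of the edge in row $i$, and $S_i(Y^{u,2},J,h)$ depends only on the second. We have thus given each vertex a list of at most $\tau$ labels. Choosing a random label from each nonempty list shows that at most a $\tau^2\eta=1/4$ fraction of the edges have an allowed pair in their lists. So row $i$ satisfies~\eqref{eq:admit} for $\omega=1$ with probability at most $1/4$.

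By Markov's inequality, stage $u$ admits $1$ at $h$ with probability at most $1/2$. The stages are independent given $Y$ and $J$. Hence the probability that all stages admit $1$ at a common $h$ is at most $q2^{-\lambda}\le1/20$. By Lemma~\ref{lem:sound}, $B$ masters a draw with probability at most $1/10$. Lemma~\ref{lem:sample} now shows that, with probability at least $3/4$, no small set is feasible. In that case the optimum exceeds $Mq/A^5\ge k^{1-\eps}M$, by~\eqref{eq:params}.

For constant $k$ the reduction takes polynomial time, which proves the first claim. For the second, choose $\eps<\delta/(c+1)$ and $k=\lceil(\log|\X|)^{2/\eps}\rceil$. The reduction then takes time $|\X|^{O(\log\log|\X|)}$, and the graph has $\log n\le k^{\eps}$. So $k^{1-\delta}\log^cn=o(k^{1-\eps})$, and an algorithm with that ratio would distinguish the two cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sndp}]
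Give the edges of $G$ cost $0$ and the links cost $1$. The requirement is $k+1$ rather than $k$, a difference that is absorbed by decreasing $\eps$. This proves the claim for rooted $k$-connectivity and for VC-SNDP.

For subset connectivity we use the standard reduction from the rooted problem (see~\cite{Lae15}). No link meets the root. Subdivide every edge at the root, and replace the root by a clique $K$ of $k+2$ vertices, each adjacent to all subdivision vertices. The new edges have cost $0$. The terminals are the sources and the vertices of $K$. We enlarge $K$ if necessary to have at least $2(k+1)$ terminals.

Suppose $B$ is feasible for the rooted instance. Then each source has $k+1$ paths to distinct vertices of $K$ that share only the source. After deleting any $k$ vertices and edges in total, the rest of $K$ is connected, and every remaining source reaches it. By Menger's theorem, $B$ is feasible for the subset instance. Conversely, take $k+1$ internally disjoint paths from a source to a vertex of $K$, and stop each when it first enters $K$. They give $k+1$ internally disjoint paths to the root. So the two instances have the same feasible link sets.
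\end{proof}

\section{A $k^{1-\eps}$ lower bound for Online SVCA}\label{sec:online}

We may again assume $\eps<1$. Take $\alpha=\lceil2/\eps\rceil+1$. Let $\Sigma=\Omega=\F$ be a fixed finite field with $|\F|\ge2(2\tau^{\alpha})^{\tau+1}$. Let $r=(\tau+1)\ell$, which is at most $\lambda$, and let $Z=\F^r$. Then $|Z|=qA$.

\paragraph{The tests.}
Let $\mu=(\alpha-1)\lceil(dr)^{1/(\alpha-1)}\rceil$, so that $\binom{\mu}{\alpha-1}\ge dr$, and let $\X=\F^{\mu}$. Assign distinct $(\alpha-1)$-element sets $U_{\nu,u}\subseteq[\mu]$ to the pairs $(\nu,u)\in[d]\times[r]$, and let $\chi_{\nu,u}\in\X$ be their indicator vectors. A sequence of keys $z^1,\dots,z^d$ defines the polynomial
\[
P(X_1,\dots,X_{\mu})=\sum_{\nu,u}z^{\nu}_u\prod_{j\in U_{\nu,u}}X_j .
\]
It has degree at most $\alpha-1$, and $P(\chi_{\nu,u})=z^{\nu}_u$.

Fix distinct nonzero elements $\theta_1,\dots,\theta_{\alpha}\in\F$. A test from $\D_{\nu,u}$ chooses a uniform $\xi\in\F^{\mu}$ and sets $x_{\beta}=\chi_{\nu,u}+\theta_{\beta}\xi$. Each $x_{\beta}$ is uniform on $\X$. The function $\psi$ interpolates a univariate polynomial of degree at most $\alpha-1$ through the given values at $\theta_1,\dots,\theta_{\alpha}$, and returns its value at $0$. The tests do not depend on the keys, and every test from $\D_{\nu,u}$ has outcome $z^{\nu}_u$ on $P$.

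\begin{lemma}\label{lem:keys}
For good tables, a small set $B$ masters a draw of any round with probability at most $1/20$.
\end{lemma}

\begin{proof}
Fix a draw with the property in Lemma~\ref{lem:sound}. For a given $h$ and stage $u$, each row satisfies~\eqref{eq:admit} for at most $\tau^{\alpha}$ outcomes. An admitted outcome needs half of the rows, so the stage admits at most $2\tau^{\alpha}$ outcomes at $h$. The number of keys $z$ for which $B$ satisfies $(R,z)$ is therefore at most
\[
q\,(2\tau^{\alpha})^{(\tau+1)\ell}\le q\,(|\F|/2)^{\ell}\le|Z|/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
By Lemmas~\ref{lem:keys} and~\ref{lem:sample}, we can fix a system in which every small set leaves at least $60qM$ diagrams unmastered. Let $G$ be its graph from Lemma~\ref{lem:graph}. Since $dr\le k$, we have $\mu=O(k^{\eps/2})$, and so $\log n=O(\mu\log k)\le k^{\eps}$.

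The adversary chooses $z^1,\dots,z^d\in Z$ independently and uniformly. For $\nu=1,\dots,d$ in turn, it presents the pairs $(s_R,t_{z^{\nu}})$ for all diagrams $R\in\mathcal R$ of round $\nu$, in a fixed order. By Lemma~\ref{lem:complete}, the set $B_P$ satisfies every demand. So the offline optimum is always at most $M$.

By Yao's principle, it suffices to show that every deterministic algorithm has expected cost at least $k^{1-\eps}M$. Let $B_{\nu}$ be the set it owns after round $\nu$, and let $B_0$ be the set it owns before the first demand. If $B_d$ is small with probability less than $1/2$, then $\E|B_d|\ge Mq/(2A^5)$, and we are done by~\eqref{eq:params}. Assume from now on that $B_d$ is small with probability at least $1/2$.

Call a diagram $R$ of round $\nu$ \emph{exposed} if $B_{\nu-1}$ does not master it, and \emph{missed} if $B_{\nu-1}$ does not satisfy $(R,z^{\nu})$. A diagram that $B_d$ does not master is exposed. Hence the expected number of exposed diagrams is at least $30qM$. The key $z^{\nu}$ is independent of $B_{\nu-1}$, so an exposed diagram is missed with conditional probability at least $1/2$. The expected number of missed diagrams is thus at least $15qM$.

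For each missed diagram, the algorithm must buy one of its items during its round. An item lies in at most $100p^2+1$ diagrams of any one round. Therefore
\[
\E|B_d|\ge\frac{15qM}{101p^2}\ge\frac{qM}{A^{2\alpha+3}}\ge k^{1-\eps}M.\qedhere
\]
\end{proof}

\end{document}
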